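\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate,hyperref}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\allowdisplaybreaks
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sym}{sym}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}

\title[An Alexandrov theorem]{An Alexandrov theorem for asymptotically Schwarzschild manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a scalar-flat end of dimension $n\geq3$ whose metric agrees with a Schwarzschild metric of positive mass up to $o(|x|^{2-n})$. We prove that the leaves of the canonical foliation are the only connected, closed, embedded constant mean curvature hypersurfaces outside a compact set. No assumption is made on stability, topology, or size. In a spin manifold of non-negative scalar curvature with such an end, the same holds for all separating hypersurfaces of small constant mean curvature that leave a compact set. The decay assumption is sharp.
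\end{abstract}

\maketitle

\section{Introduction}

In this paper we show that the uniqueness of large constant mean curvature (CMC) spheres in asymptotically Schwarzschild initial data does not depend on their stability. We begin with the setting and the known results.

Let $(M,g)$ be a connected, complete Riemannian manifold of dimension $n\geq3$, possibly with compact boundary. We call $(M,g)$ \textsl{weakly asymptotic to Schwarzschild} with mass $m>0$ if the complement of a compact set is diffeomorphic to $\{x\in\R^n:|x|>1/2\}$ and, in this chart,
\begin{equation}\label{eq:decay}
g=\Big(1+\frac{m}{2r^{n-2}}\Big)^{\frac4{n-2}}\bar g+o_3(r^{2-n}).
\end{equation}
Here $\bar g$ is the Euclidean metric, $r=|x|$, and $h=o_k(r^q)$ means that $\partial^jh=o(r^{q-j})$ for $j\leq k$. We set $r=0$ outside the chart. Hypersurfaces $\Sigma$ are always \textsl{smooth, connected, closed, and embedded in the interior of $M$}. If $\Sigma$ separates $M$, as it does when it lies in the chart, then $\Omega$ denotes the compact region it cuts off. The mean curvature $H$ is taken with respect to the normal $\nu$ pointing out of $\Omega$, so that $H=n-1$ for the Euclidean unit sphere.

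G.~Huisken and S.-T.~Yau \cite{HY} discovered that an asymptotically Schwarzschild end of dimension three is foliated by stable CMC spheres. This \textsl{canonical foliation} was constructed under general decay assumptions by C.~Nerz \cite{Nerz} for $n=3$ and by M.~Eichmair and T.~Koerber \cite{EK} for all $n$; see Appendix \ref{app:foliation}. When $n=3$, its leaves are the only stable CMC spheres that enclose a large compact set, as shown under various hypotheses by J.~Qing and G.~Tian \cite{QT}, by S.~Ma \cite{Ma1}, and in \cite{EK}. Stable surfaces that meet a given compact set were studied in \cite{CCE}, and outlying ones in \cite{BE,CEfar,EKW}. These works lead up to the theorem of O.~Chodosh and M.~Eichmair \cite[Theorem 1.1]{CE}. It states that all stable CMC surfaces of large area are leaves if $n=3$, the scalar curvature $R$ vanishes, the error in \eqref{eq:decay} is $O(r^{-2})$ with five derivatives, and $M$ has \textsl{horizon boundary}, i.e., $\partial M$ is minimal or empty and contains all closed minimal surfaces. In higher dimensions, the leaves have been characterized as isoperimetric hypersurfaces by M.~Eichmair and J.~Metzger \cite{EM}.

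In \textsl{exact} Schwarzschild, S.~Brendle \cite{Brendle} has proved the analogue of Alexandrov's theorem: all CMC hypersurfaces, stable or not, are centered spheres. His proof relies on the warped product structure. Our main result is a theorem of this kind that requires no symmetry.

\begin{theorem}\label{thm:main}
Let $(M,g)$ be weakly asymptotic to Schwarzschild with mass $m>0$, and assume that $R=0$ outside a compact set. There are a compact set $K\subset M$ and $H_0>0$ such that the following hold.
\begin{enumerate}[\rm(a)]
\item Every CMC hypersurface that is disjoint from $K$ is a leaf of the canonical foliation.
\item Assume also that $M$ is spin, that $R\geq0$, and that $\partial M$ is minimal or empty. Every separating CMC hypersurface with $|H|\leq H_0$ that is not contained in $K$ is a leaf of the canonical foliation.
\end{enumerate}
\end{theorem}

Recall that orientable $3$-manifolds are spin. For stable surfaces, we obtain the theorem of \cite{CE} with a sharp decay rate and two fewer derivatives.

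\begin{corollary}\label{cor:stable}
Let $(M,g)$ be a $3$-manifold with horizon boundary that is weakly asymptotic to Schwarzschild with mass $m>0$. Assume that $R\geq0$ and that $R=0$ outside a compact set. Then all stable CMC surfaces of sufficiently large area belong to the canonical foliation.
\end{corollary}

We comment on the hypotheses.
\begin{enumerate}[(i)]
\item Both results fail if $o$ is replaced by $O$ in \eqref{eq:decay}. Indeed, the time-symmetric case of the construction of Y.~Mao and Z.~Tao \cite{MT}, which sharpens that of A.~Carlotto and R.~Schoen \cite{CS}, gives scalar-flat metrics $\bar g+O(r^{2-n})$ of positive mass that are Euclidean outside a cone.
\item The condition $R=0$ near infinity cannot be weakened to $R\geq0$, by the examples in \cite{CEfar}. Unstable CMC spheres in ends with non-zero scalar curvature are constructed in \cite{Ma2}. For stable spheres, certain monotonicity conditions on $R$ suffice \cite{CEfar,EKW}; we do not pursue these here.
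\item The spheres near the horizon of Schwarzschild show that $K$ is needed in (b). We do not know whether the spin condition or the bound $|H|\leq H_0$ can be dropped there.
\end{enumerate}

In Section \ref{sec:deduction}, we deduce Theorem \ref{thm:main} from the next two results. They are proved in Sections \ref{sec:outlying} and \ref{sec:centering}.

\begin{theorem}\label{thm:outlying}
Let $(M,g)$ be as in Theorem \ref{thm:main} and let $r_*$ be sufficiently large. No CMC hypersurface bounds a compact region in $\{r\geq r_*\}$.
\end{theorem}

\begin{theorem}\label{thm:centering}
Let $(M,g)$ be as in Theorem \ref{thm:main}\,{\rm(b)} and let $r_*$ be sufficiently large. Let $\Sigma_k\not\subset\{r\leq r_*\}$ be separating CMC hypersurfaces with $H(\Sigma_k)=(n-1)/\lambda_k$ and $\lambda_k\to\infty$. Then $\Sigma_k$ lies in the chart for large $k$, and $\lambda_k^{-1}\Sigma_k$ converges to the centered unit sphere as a graph in $C^2$.
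\end{theorem}

Let us outline the proofs. Without stability, there are no a priori bounds on curvature or area, and $\Sigma$ might be a cluster of many spheres joined by necks. We therefore rely on integral identities. Scale so that $H=n-1$. Following R.~Reilly \cite{Reilly}, solve $\Delta u=n$ in $\Omega$ with $u=0$ on $\Sigma$, and consider
\[
E=\nabla^2u-g-u\Ric.
\]
This tensor appears in the approach of J.~Li and C.~Xia \cite{LX} to Brendle's theorem. The identity behind Proposition \ref{prop:energy} is a perturbed form of those in \cite{LX,MP,FP}. Its error terms are linear in the perturbation of the metric. They are much larger than the effect we need to detect, which is quadratic in the curvature. The first main point, Lemma \ref{lem:quadratic}, is that these errors can be rewritten as quadratic expressions, with constants independent of the shape of $\Omega$. For outlying $\Omega$, this shows that $E$ is much smaller than $u\Ric$ in $L^2$. The curl of $E$ then forces $u$ to be nearly radial, which is impossible.

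If $\Omega$ meets the center of $M$, the same estimates show that it is close to a union of unit balls; compare the use of the torsion function by G.~Ciraolo and F.~Maggi \cite{CM}. The second main point is a spinorial identity that places one of these balls at the origin. It combines E.~Witten's formula for the mass \cite{Witten} with the spinorial approach to the Alexandrov and Heintze--Karcher theorems in \cite{HMZ,Montiel}. Its use when $\Sigma$ passes through the center is motivated by the positive mass theorem for half-spaces \cite{ABL}. The remaining balls are then excluded by the curl argument.

\section{Some estimates for the torsion function}\label{sec:torsion}

Let $\Sigma$ be a separating CMC hypersurface with $H=(n-1)/\lambda>0$. We replace $g$ by $\lambda^{-2}g$ and $x$ by $x/\lambda$. Then $H=n-1$ and the mass becomes $\mu=m\lambda^{2-n}$. We write
\[
\varphi=\mu r^{2-n},\qquad g=\Big(1+\frac{2\varphi}{n-2}\Big)\bar g+\sigma,\qquad \kappa=\frac{\varphi}{r^2},\qquad \ell=\frac r{1+r},\qquad\theta=\ell^2\kappa.
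\]
Let $\Omega_t=\Omega\cap\{r>t\}$ and $\Sigma_t=\Sigma\cap\{r>t\}$. Coordinate balls are denoted by $B(x,t)$. We fix a smooth, radial, non-decreasing function $\eta$ with $\eta=0$ on $\{r\leq1\}$ and $\eta=1$ on $\{r\geq2\}$.

Let $s\in[0,1/4]$, where $s=0$ is allowed only if $\Omega$ lies in the chart. We call $(\Omega,u)$ \textsl{$(\eps,s)$-admissible} if
\begin{equation}\label{eq:A1}
R=0,\qquad\varphi\leq\eps,\qquad|\partial^j\sigma|\leq\eps\varphi r^{-j}\quad(j\leq3)
\end{equation}
on $\Omega_s$, and $u\leq0$ is a smooth function on $\Omega_s$, extended by zero outside $\Omega$, with
\begin{equation}\label{eq:A2}
\Delta u=n\text{ in }\Omega_s,\qquad u=0\text{ on }\Sigma_s,\qquad\sup_{\Omega_s}|u|\leq\sup_{\{r\geq L\}}|u|+L^2\quad\text{for all }L\geq1.
\end{equation}
The conditions \eqref{eq:A1} are scaling invariant and hold outside a compact subset of $M$ that depends only on $\eps$. In our applications, the last condition in \eqref{eq:A2} holds because $|u|+r^2$ is subharmonic.

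Throughout this section, $(\Omega,u)$ is $(\eps,s)$-admissible with $\eps\leq\eps_0(n)$ small, and constants depend only on $n$. By \eqref{eq:A1},
\begin{equation}\label{eq:ricci}
|\Ric+\partial^2\varphi|+r\,|\partial(\Ric+\partial^2\varphi)|\leq C\eps\kappa.
\end{equation}
In particular, $\Ric$ is invertible where \eqref{eq:A1} holds.

\begin{lemma}\label{lem:gradient}
We have $|u|\leq C$ on $\Omega_s$. For $x\in\Omega_{2s}$ and $\ell=\ell(x)$,
\[
|\nabla u(x)|\leq C\Big(\ell+\ell^{-1}\sup_{B(x,\ell/4)}|u|\Big).
\]
\end{lemma}

\begin{proof}
Let $d$ be the distance to $\Sigma$ in $\Omega$. By the Riccati equation, $\Delta d\leq-(n-1)+d\sup|\Ric|$ in the barrier sense, where the supremum is taken along a shortest geodesic to $\Sigma$.

No ball $B(x,2)$ with $|x|\geq10$ lies in $\Omega$. Otherwise we could slide it outward until it touches $\Sigma$ and obtain $H\leq(n-1)/2+C\eps$. Hence $d\leq3$ and $\Delta d\leq-1$ on $\Omega_{10}$. Let $M_0=\sup_{\Omega_s}|u|$ and $|x_0|\geq L>20$. On $\Omega\cap B(x_0,L/2)$, the maximum principle gives
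\[
|u|\leq(n+CM_0L^{-2})\,d+4M_0L^{-2}|x-x_0|^2.
\]
For $L=L(n)$ large, $|u(x_0)|\leq3n+M_0/2$. Now \eqref{eq:A2} gives $M_0\leq C$.

Next, let $M_1=\sup_{B(x,\ell/4)}|u|$ and $t=\ell/20$. If $B(x,t/2)\subset\Omega$, we use the interior gradient estimate. Otherwise, let $y\in\Sigma$ minimize $|x-y|$. On $\Omega\cap B(y,t)$, we have $d\leq2t$ and $\Delta d\leq1/(8t)$, so that $\Delta(d-d^2/(8t))\leq-1/(8t)$. By the maximum principle,
\begin{equation}\label{eq:barrier}
|u(z)|\leq C\Big(t+\frac{M_1}t\Big)\Big(d-\frac{d^2}{8t}\Big)+M_1\frac{|z-y|^2}{t^2}\leq C\Big(t+\frac{M_1}t\Big)|z-y|
\end{equation}
on this set. The interior estimate on $B(x,|x-y|)$ completes the proof.
\end{proof}

Let $\hat E=\nabla^2u-g$ and $E=\hat E-u\Ric$. We set
\[
\cE_t=\int_{\Omega_t}|E|^2+(n-1)\int_{\Sigma_t}(u_\nu-1)^2,\qquad
\cI_t=\int_{\Omega_t}(\theta^2+u^2\kappa^2)+\int_{\Sigma_t}\theta^2.
\]
We also use $p=(|\nabla u|^2-2u)^{1/2}$, the square root of Weinberger's function \cite{Weinberger}. It is positive by the strong maximum principle and Hopf's lemma. Note that $p=u_\nu$ on $\Sigma$ and that $\nabla p=\hat E(\nabla u/p)$, so $|\nabla p|\leq|\hat E|$.

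\begin{lemma}
Let $t\in[2s,1]$. For every Lipschitz function $h$,
\begin{equation}\label{eq:friedrichs}
\int_{\Omega_t}h^2\leq C\int_{\Sigma_t}h^2+C\int_{\Omega_t}|\nabla h|^2.
\end{equation}
In particular,
\begin{equation}\label{eq:p}
\int_{\Omega_t}(p-1)^2\leq C\cE_t+C\int_{\Omega_t}u^2\kappa^2.
\end{equation}
For every smooth $h\geq0$ on $\Omega$ that is supported in $\Omega_s$,
\begin{equation}\label{eq:area}
\int_\Sigma h\leq\int_\Sigma h\,(u_\nu-1)^2+2\int_\Omega(nh-u\Delta h).
\end{equation}
\end{lemma}

\begin{proof}
We have $\Div(\ell\nabla r)\geq1/(1+r)$. By Lemma \ref{lem:gradient}, the field $Y=\eta\nabla u+C\ell\nabla r$ is bounded and has divergence at least $1$ if $C$ is large. It points into $\Omega_t$ along $\{r=t\}$. Integrating $\Div(h^2Y)$ gives \eqref{eq:friedrichs}. Estimate \eqref{eq:area} follows from $1\leq(u_\nu-1)^2+2u_\nu$ and Green's formula.
\end{proof}

For a $2$-tensor $\pi$ on $\Omega$, let
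\[
T(\pi)=\int_\Sigma\tr_\Sigma\pi-(n-1)\int_\Omega\tr\pi,\qquad
S(\pi)=\int_\Omega\langle E,\pi\rangle+\int_\Sigma(u_\nu-1)\tr_\Sigma\pi.
\]
For $S$, we require that $\pi$ be supported in $\Omega_s$. By the first variation formula, $T(\nabla Y)=0$ for every vector field $Y$ that vanishes near $\partial M$. Let $DR(\pi)=\Div\Div\pi-\Delta\tr\pi-\langle\Ric,\pi\rangle$ be the linearized scalar curvature. For symmetric $\pi$ supported in $\Omega_s$, two integrations by parts give
\begin{equation}\label{eq:ST}
\int_\Omega u\,DR(\pi)=\int_\Omega\langle\nabla^2u-ng-u\Ric,\pi\rangle+\int_\Sigma u_\nu\tr_\Sigma\pi=S(\pi)+T(\pi).
\end{equation}
For round balls, a related computation appears in \cite{BE,CEfar}. Since $DR(\mathcal L_Yg)=Y(R)=0$, we obtain
\begin{equation}\label{eq:divfree}
S(\nabla Y)=0\qquad\text{for every vector field $Y$ supported in $\Omega_s$.}
\end{equation}

The next lemma is the key estimate. It bounds $S(\pi)$ in terms of $\kappa$, although $\pi$ itself has the much larger size $r^2\kappa$.

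\begin{lemma}\label{lem:quadratic}
Let $\pi$ be symmetric and supported in $\{r\geq1\}$, with $|\nabla^j\pi|\leq\varphi r^{-j}$ for $j\leq2$. With $\beta=\min\{\eps,\mu\}$,
\[
|S(\pi)|\leq C\beta(\cE_1+\cI_1)+C(\cE_1\cI_1)^{1/2}.
\]
\end{lemma}

\begin{proof}
On $\Omega_1$, we have $\varphi\leq\beta$, $\kappa\leq4\theta$, and $p\leq C$. Let $y=\nabla u$ and $z=y/p$. Then $|z|\leq1$, $|\nabla z|\leq C(1+|\hat E|)/p$, and $z=\nu$ on $\Sigma$. In an orthonormal frame, define
\[
Y_i=\pi_{ij}y_j-\tfrac12(\nabla_i\pi_{jk})y_jy_k,\qquad\Theta_{ij}=p\big(\pi_{ij}-(\nabla_i\pi_{jk})y_k\big)+Y_iz_j.
\]
Since $|Y|\leq C\beta p$, we have $|\Theta|\leq C\beta p$ and $|\nabla\Theta|\leq C\beta(1+|\hat E|)$. Using $\nabla y=g+\hat E$, we compute
\[
\nabla_l(pY_i)=p\,\pi_{il}+p(\nabla_l\pi_{ij}-\nabla_i\pi_{lj})y_j-\tfrac12p(\nabla_l\nabla_i\pi_{jk})y_jy_k+\Theta_{ij}\hat E_{lj}.
\]
The second term is antisymmetric in $i$ and $l$, so $S$ vanishes on it. The third term is $O(\kappa)$. By \eqref{eq:divfree}, \eqref{eq:p}, and the Cauchy--Schwarz inequality,
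\[
|S(\pi)|\leq C\beta(\cE_1+\cI_1)+C(\cE_1\cI_1)^{1/2}+\Big|\int_\Sigma(p-1)(\delta_{il}-\nu_i\nu_l)\Theta_{ij}\hat E_{lj}\Big|.
\]
We have no control of $\hat E$ on $\Sigma$, so we move the last integral to $\Omega$. With $F_{ilj}=(p-1)(z_i\Theta_{lj}-z_l\Theta_{ij})$, it equals
\[
\int_\Sigma\nu_iF_{ilj}\hat E_{lj}=\int_\Omega(\nabla_iF_{ilj})\hat E_{lj}+\frac12\int_\Omega F_{ilj}(\nabla_i\hat E_{lj}-\nabla_l\hat E_{ij}).
\]
By the Ricci identity, $\nabla_i\hat E_{lj}-\nabla_l\hat E_{ij}=O(\kappa)$. Moreover, $|F|\leq C\beta|p-1|$ and $|\nabla F|\leq C\beta(|\hat E|+|p-1|)$. By \eqref{eq:p}, both integrals are bounded by $C\beta(\cE_1+\cI_1)$.
\end{proof}

Given $b\in\R^n$ with $|b|\leq\eps s$, let
\[
X=(x^i+b^i)\partial_i,\qquad f=1-\varphi,\qquad W=X-f\nabla u+u\nabla f.
\]
We take $b=0$ unless stated otherwise. A direct computation gives
\begin{equation}\label{eq:W}
\sym\nabla W=\pi_X+uQ-fE,\qquad\text{where}\quad\pi_X=\tfrac12\mathcal L_Xg-fg,\quad Q=\nabla^2f-f\Ric.
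\end{equation}
In coordinates, $\pi_X=\varphi(g-\bar g)+\frac12x^i\partial_i\sigma+\frac12b^i\partial_ig$. Thus, by \eqref{eq:A1} and \eqref{eq:ricci},
\begin{equation}\label{eq:errors}
|\nabla^j\pi_X|\leq C\eps\varphi r^{-j}\quad(j\leq2),\qquad|Q|+r|\nabla Q|\leq C\eps\kappa.
\end{equation}

\begin{proposition}\label{prop:energy}
If $s=0$, then $\cE_0\leq C\eps\,\cI_0$. If $s>0$, then, with $A_s=\{2s\leq r\leq4s\}$,
\[
\cE_{4s}\leq C\eps\,\cI_{2s}+Cs^{-2}\int_{\Omega\cap A_s}|W|^2+C\area(\Sigma\cap A_s).
\]
\end{proposition}

\begin{proof}
Let $\zeta=\eta(x/(2s))$ if $s>0$ and $\zeta=1$ if $s=0$. On $\Sigma$, we have $\tr_\Sigma E=(n-1)(u_\nu-1)$. Hence
\[
\cE:=S(\zeta^2E)=\int_\Omega\zeta^2|E|^2+(n-1)\int_\Sigma\zeta^2(u_\nu-1)^2\geq\cE_{4s}\geq\cE_1.
\]
We apply \eqref{eq:divfree} to $\zeta^2W$ and use \eqref{eq:W} to find
\[
\tfrac12\cE\leq S(\zeta^2fE)=S(\eta\pi_X)+S\big(\zeta^2(1-\eta)\pi_X+\zeta^2uQ\big)+2S(\zeta\,d\zeta\otimes W).
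\]
By Lemma \ref{lem:quadratic} and \eqref{eq:errors}, the first term on the right is at most $C\eps(\cE+\cI_{2s})$. So is the second, because $\varphi\leq9\theta$ on $\{r\leq2\}$. For the third, we use Young's inequality and the fact that the part of $W$ tangent to $\Sigma$ is that of $X$, which is $O(s)$ on $A_s$.
\end{proof}

We now show that $E$ can be small compared to the curvature only if $u$ is nearly radial.

\begin{lemma}\label{lem:curl}
Let $(\Omega_k,u_k)$ be $(\eps_k,s)$-admissible with $\eps_k\to0$. Let $B(x_k,t_k)\subset(\Omega_k)_s$ with $t_k\leq|x_k|/2$, and let $M_k>0$. Assume that the functions $v_k(z)=u_k(x_k+t_kz)/M_k$ on the unit ball are uniformly Lipschitz and converge to $v$, that the fields $(x_k+t_kz)/|x_k+t_kz|$ converge to $e(z)$, and that
\[
\int_{B(x_k,t_k)}|E_k|^2=o\big(M_k^2\,\kappa(x_k)^2\,t_k^n\big).
\]
Then the gradient of $v$ is parallel to $e$ almost everywhere.
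\end{lemma}

\begin{proof}
Let $w$ be a Euclidean unit vector tangent to the centered spheres. Up to errors $O(\eps_k\kappa)$, the curvature tensor is that of Schwarzschild. There, to leading order, radial planes have curvature $-(n-2)\kappa$ and $\Ric(\partial_r,\partial_r)=-(n-1)(n-2)\kappa$. By \eqref{eq:ricci}, $\nabla\Ric$ is totally symmetric up to $O(\eps_k\kappa/r)$. The Ricci identity therefore gives
\[
(\nabla_wE_k)(\partial_r,\partial_r)-(\nabla_{\partial_r}E_k)(w,\partial_r)=n(n-2)\kappa\,\partial_wu_k+O\big(\eps_k\kappa(|\nabla u_k|+|u_k|/r)\big).
\]
We choose $w$ to be smooth in $z$ with uniform bounds and multiply by $t_k/(M_k\kappa)$. As functions of $z$, the left side tends to zero in distributions and the error tends to zero uniformly. Hence $\partial_wv_k\to0$ in distributions.
\end{proof}

\section{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:stable}}\label{sec:deduction}

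Let $r_*$ be large. If a separating CMC hypersurface $\Sigma$ is not contained in $\{r\leq r_*\}$, comparison with a centered sphere at an outermost point gives
\begin{equation}\label{eq:outermost}
H\geq\frac{n-1}{2\max_\Sigma r}>0.
\end{equation}
Suppose that (b) fails for $K=\{r\leq r_*\}$ and every $H_0>0$. Then there is a sequence as in Theorem \ref{thm:centering} that contains no leaf. This contradicts Theorem \ref{thm:foliation}. Thus (b) holds for this and every larger $K$.

Assertion (a) concerns only the end. By Lemma \ref{lem:fill}, we may assume that the hypotheses of (b) hold. Let $K=\{r\leq r_1\}$ with $r_1\geq r_*$, and let $\Sigma$ be a CMC hypersurface disjoint from $K$. By Theorem \ref{thm:outlying}, $K\subset\Omega$. Comparison at an innermost point gives $0<H\leq2(n-1)/r_1$. If $r_1$ is large, (b) shows that $\Sigma$ is a leaf. This proves Theorem \ref{thm:main}.

For Corollary \ref{cor:stable}, we use \cite[Theorem 1.10]{CCE}. It applies to asymptotically flat $3$-manifolds with $R\geq0$ and horizon boundary that contain no properly embedded, totally geodesic, flat plane along which $R=0$. It states that stable CMC surfaces of sufficiently large area avoid any given compact set. Along such a plane, the Gauss and Codazzi equations give $\Ric(\nu,\cdot)=0$. By \eqref{eq:ricci}, this is impossible near infinity. The corollary now follows from Theorem \ref{thm:main}\,(a).

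\section{Proof of Theorem \ref{thm:outlying}}\label{sec:outlying}

Suppose that a CMC hypersurface $\Sigma$ bounds $\Omega\subset\{r\geq r_*\}$. By \eqref{eq:outermost}, we may rescale as in Section \ref{sec:torsion}. Let $\Delta u=n$ in $\Omega$ with $u=0$ on $\Sigma$. Then $(\Omega,u)$ is $(\eps,0)$-admissible, where $\eps\to0$ as $r_*\to\infty$. The set $\R^n\setminus\Omega$ is connected, unbounded, and contains the origin. Hence
\begin{equation}\label{eq:zero}
\text{$u$ has a zero on every centered sphere.}
\end{equation}
Let $I=\int_\Omega\theta^2$ and $J=\int_\Omega u^2\kappa^2$. Constants depend only on $n$.

\begin{lemma}\label{lem:IJ}
We have $\cI_0\leq C(\cE_0+J)$.
\end{lemma}

\begin{proof}
Note that $\theta\leq\min\{\eps,\kappa\}$ and $|\Delta\theta^2|\leq C\theta\kappa$. Integrating by parts,
\[
\int_\Omega\theta^2p^2=(n+2)\int_\Omega\theta^2|u|+\frac12\int_\Omega u^2\Delta\theta^2\leq C(IJ)^{1/2}+CJ.
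\]
Since $1\leq2p^2+2(p-1)^2$, \eqref{eq:p} gives $I\leq C(\cE_0+J)$. By \eqref{eq:area}, $\int_\Sigma\theta^2\leq C(\cE_0+I+J)$.
\end{proof}

\begin{lemma}\label{lem:JE}
If $\eps$ is sufficiently small, then $J\leq C\cE_0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:gradient}, $|\partial u|\leq C_0$ on $\{r\geq1\}$. Let $L=C_0+\sqrt n+2$. A \textsl{cell} is either an annulus $\{2^{-i-1}L\leq r\leq2^{-i}L\}$ with $i\geq0$ or a closed unit lattice cube that meets $\{r\geq L\}$. For a cell $\Gamma$, let $\hat\Gamma=\bigcup_{x\in\Gamma}B(x,\ell(x)/2)$, and call the cells that meet $\hat\Gamma$ the \textsl{neighbors} of $\Gamma$. The sets $\hat\Gamma$ have bounded overlap, and each cell is a neighbor of a bounded number of cells. Let $\ell_\Gamma$ and $\kappa_\Gamma$ be the values of $\ell$ and $\kappa$ at some point of $\Gamma$. They are comparable to the values on all neighbors. Put
\[
M_\Gamma=\sup_\Gamma|u|,\qquad J_\Gamma=M_\Gamma^2\kappa_\Gamma^2\ell_\Gamma^n.
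\]

Call $\Gamma$ \textsl{thick} if $M_\Gamma\geq\delta\ell_\Gamma^2$. There are finitely many thick cells, and the other cells contribute at most $C\delta^2I$ to $J$. By Lemma \ref{lem:IJ}, we can fix $\delta=\delta(n)>0$ so that
\[
J\leq C\cE_0+C\sum_{\Gamma\text{ thick}}J_\Gamma.
\]
Call a thick cell \textsl{good} if $M_{\Gamma'}\leq\Lambda M_\Gamma$ for all its neighbors $\Gamma'$. For large $\Lambda$, a thick cell that is not good has a thick neighbor $\Gamma'$ with $J_\Gamma\leq C\Lambda^{-2}J_{\Gamma'}$. We can thus fix $\Lambda=\Lambda(n)$ so that the good cells carry at least half of the sum. It remains to show that
\[
J_\Gamma\leq C\int_{\Omega\cap\hat\Gamma}|E|^2\qquad\text{for every good cell $\Gamma$,}
\]
provided $\eps$ is small. If not, there is a sequence of examples with $\eps\to0$ in which the integral is $o(J_\Gamma)$. We pass to subsequences freely.

Suppose that the cells are annuli. We rescale them to a fixed annulus and divide $u$ by $M_\Gamma$. By Lemma \ref{lem:gradient}, the resulting functions have Lipschitz constant at most $C(\delta^{-1}+\Lambda)$ on a slightly larger annulus. They converge to a function $v\leq0$ that does not vanish identically. Lemma \ref{lem:curl} applies near each point of $\{v<0\}$ and shows that the gradient of $v$ is radial there. As spheres are connected, $v$ is a negative constant on some centered sphere. This contradicts \eqref{eq:zero}.

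Suppose that the cells are cubes. Then $\delta/4\leq M_\Gamma\leq C$, so $\Omega$ contains a ball of fixed radius centered in $\Gamma$. On these balls, after translation, $u$ converges to a function $v$ with $\partial^2v=\bar g$. If the cubes diverge, Lemma \ref{lem:curl} shows that the gradient of $v$ is parallel to a fixed vector, which is absurd. Otherwise, no translation is needed. The gradient of $v$ is then radial and of the form $x-c$, so $c=0$. Hence $|x|\leq C_0$ at a point of the cube, contrary to the choice of $L$.
\end{proof}

By Lemmas \ref{lem:IJ} and \ref{lem:JE} and Proposition \ref{prop:energy},
\[
0<\cI_0\leq C\cE_0\leq C\eps\,\cI_0.
\]
This is impossible for small $\eps$, and Theorem \ref{thm:outlying} follows.

\section{Proof of Theorem \ref{thm:centering}}\label{sec:centering}

We take $r_*$ so large that Theorem \ref{thm:outlying} applies and \eqref{eq:A1} holds with $\eps=\eps_0$ on $\{r\geq r_*\}$. It suffices to prove the assertion for a subsequence. We rescale by $\lambda_k$ and mostly omit the index $k$. Constants may now depend on $(M,g)$ and $r_*$. The symbol $o(\cdot)$ refers to $k\to\infty$ with all other parameters fixed. Let
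\[
\rho=r_*/\lambda_k,\qquad a=n-5/4.
\]
Note that $\mu$ is a fixed multiple of $\rho^{n-2}$. The region $\Omega$ meets $\{r\leq\rho\}$ by Theorem \ref{thm:outlying}, and $\Sigma$ meets $\{r\geq1/2\}$ by \eqref{eq:outermost}.

Let $u$ solve $\Delta u=n$ in $\Omega_\rho$ with zero boundary values. For every fixed $s\in(0,1/4]$, the pair $(\Omega,u)$ is $(o(1),s)$-admissible. By Lemma \ref{lem:gradient}, we may assume that $u$ converges locally uniformly in $\R^n\setminus\{0\}$ to a bounded function $u_\infty$.

\begin{lemma}\label{lem:bubbles}
Along a subsequence, $\cE_s\to0$ and $\cI_s=O(\mu^2)$ for every $s>0$, and
\begin{equation}\label{eq:growth}
\int_{\Sigma_{2\rho}}\min\{r^{-a},r^{-2n}\}\leq C.
\end{equation}
The function $u_\infty$ extends to a Lipschitz function on $\R^n$. The set $U=\{u_\infty<0\}$ is a disjoint union of unit balls $B(c,1)$, on which $u_\infty=(|x-c|^2-1)/2$. Locally in $\R^n\setminus\{0\}$, we have $\Omega\to U$ in measure, and $\Sigma\to\partial U$ in Hausdorff distance and as varifolds with multiplicity one.
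\end{lemma}

\begin{proof}
Let $\tau_0$ be as in Lemma \ref{lem:monotonicity}. We apply \eqref{eq:area} to $h=\eta(2x/\tau_0)r^{-2n}$, and then Lemma \ref{lem:monotonicity} with $\chi=1$, $t=\rho$, and $\tau=\tau_0$. This bounds the left side of \eqref{eq:growth} by $C(1+\cE_{\tau_0/2})$. In particular, $\cI_s\leq O(\mu^2)(1+\cE_{\tau_0/2})$. By Proposition \ref{prop:energy},
\begin{equation}\label{eq:coarse}
\cE_{4s}\leq(Cs^a+o(1))(1+\cE_{\tau_0/2})+Cs^{n-2}\sup_{\Omega\cap A_s}|\nabla u|^2.
\end{equation}
Fixing a small $s$ and using Lemma \ref{lem:gradient}, we see that $\cE_{\tau_0/2}$ is bounded. This gives \eqref{eq:growth} and the bound on $\cI_s$.

We may thus assume that $\Sigma$ converges in $\R^n\setminus\{0\}$ to a varifold $V$ with mean curvature bounded by $n-1$. Since $\|V\|(B(0,s))\leq Cs^a$ and $a>1$, the mean curvature bound holds across the origin. Let $Z\subset\R^n$ be the support of $V$. By \eqref{eq:density}, $\Sigma\to Z$ in Hausdorff distance locally in $\R^n\setminus\{0\}$. Hence $u_\infty=0$ on $Z\setminus\{0\}$. On each component of $\R^n\setminus(Z\cup\{0\})$, we have $u\to u_\infty$ in $C^1_{loc}$, and either $u_\infty=0$ or $\bar\Delta u_\infty=n$.

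We claim that $\limsup_k\sup_{\Omega\cap A_s}|\nabla u|$ stays bounded as $s\to0$. If $0\notin Z$, this holds because the singularity of the bounded function $u_\infty$ is removable. Suppose that $0\in Z$, and let $d$ be the Euclidean distance to $Z$. We use the maximum principle for varifolds \cite{White}: at a local maximum of $h|_Z$, the $n-1$ smallest eigenvalues of $\partial^2h$ have sum at most $(n-1)|\partial h|$. Let a smooth function $h$ touch $d$ from below at $x\notin Z$, and let $z\in Z$ be nearest to $x$. Then $e=\partial h(x)$ is the unit vector along $x-z$, we have $\partial^2h(e,e)\leq0$ at $x$, and $h(\cdot+x-z)|_Z$ has a local maximum at $z$. Applying the maximum principle to $\exp(\Lambda h(\cdot+x-z))$ and letting $\Lambda\to\infty$, we get $\tr_{e^\perp}\partial^2h(x)\leq n-1$. Thus $\bar\Delta d\leq n-1$ off $Z$ in the viscosity sense. We can now use the barrier \eqref{eq:barrier} for $u_\infty$, with $y=0$ and $t=1/(8n)$. The origin is handled by adding $\delta r^{2-n}$ and letting $\delta\to0$. We find $|u_\infty|\leq Cr$, and the claim follows from Lemma \ref{lem:gradient}.

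By \eqref{eq:coarse}, $\limsup_k\cE_{4s}\to0$ as $s\to0$. Since $\cE_s$ is non-increasing in $s$, it follows that $\cE_s\to0$ for every $s>0$. In particular, $\partial^2u_\infty=\bar g$ on $U$. The claim also shows that $u_\infty$ is Lipschitz.

The distributional Laplacians $\Delta u=n1_\Omega-u_\nu\mathcal H^{n-1}|_\Sigma$ are locally bounded measures in $\R^n\setminus\{0\}$. Uniform convergence therefore implies that $\nabla u\to\partial u_\infty$ in $L^2_{loc}$. By \eqref{eq:p}, $1_\Omega\to(|\partial u_\infty|^2-2u_\infty)^{1/2}$ in $L^2_{loc}$. This limit vanishes almost everywhere outside $U$, and it must equal $1$ on $U$. Thus $\Omega\to U$, and $u_\infty=(|x-c|^2-1)/2$ on each component of $U$. Since $u_\infty=0$ on $\partial U$, the component is $B(c,1)$. Finally, since $\cE_s\to0$,
\begin{equation}\label{eq:measure}
\|V\|=n1_U-\bar\Delta u_\infty=\mathcal H^{n-1}|_{\partial U}.
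\end{equation}
As $V$ has bounded mean curvature and positive density, it is rectifiable, and so it is determined by $\|V\|$.
\end{proof}

Our next goal is to show that one of these balls is centered at the origin. We use the notation of Appendix \ref{app:spinors}. Let $\psi_0$ be the spinor from Lemma \ref{lem:harmonic} and $N=|\psi_0|^2$. Let $\psi$ solve
\[
\cD\psi=n\psi_0\quad\text{in }\Omega,\qquad\gamma(\nu)\psi=\psi\quad\text{on }\partial\Omega.
\]
For a Euclidean ball $B(c,1)$ and constant $\psi_0$, the solution is $\psi_0+\gamma(x-c)\psi_0$. We measure the deviation from this model by $\cT=\nabla\psi-\gamma(\cdot)\psi_0$, $\cB=\psi-\psi_0-\gamma(\nu)\psi_0$, and
\[
\cF=\int_\Omega\Big(|\cT|^2+\frac R4|\psi|^2\Big)+\frac{n-1}2\int_\Sigma|\cB|^2.
\]
Let $s\in(0,1]$. On $\Omega_s$, the derivative of $\psi-\psi_0-\gamma(\nabla u)\psi_0$ is $\cT+O(|\hat E|)+O(\mu r^{1-n})$. Its boundary value is $\cB+O(|u_\nu-1|)$. By \eqref{eq:friedrichs},
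\begin{equation}\label{eq:psiu}
\int_{\Omega_s}|\psi-\psi_0-\gamma(\nabla u)\psi_0|^2\leq C\cF+o(1).
\end{equation}
Let $\omega$ be the area of the unit sphere in $\R^n$, and let $\tilde X=\eta(x/(4\rho))\,x^i\partial_i$.

\begin{lemma}\label{lem:F}
We have $\cF=(n-1)\,\omega\,\mu\,|u_\infty(0)|+o(\mu)$.
\end{lemma}

\begin{proof}
Note that $|\cT|^2=|\nabla\psi|^2-nN$ and $|\cB|^2=|\psi|^2-4\langle\psi,\psi_0\rangle+2N$. By \eqref{eq:green},
\[
\int_\Sigma\langle\psi,\psi_0\rangle=n\int_\Omega N+\int_\Omega\langle\psi,\cD\psi_0\rangle.
\]
Together with \eqref{eq:lichnerowicz}, this gives the identity
\begin{equation}\label{eq:F}
\cF=T(Ng)-2(n-1)\int_\Omega\langle\psi,\cD\psi_0\rangle.
\end{equation}

We first estimate the last term. The spinor $\cD\psi_0$ has size $O(1/\rho)$ and is supported in $\{4\rho\leq r\leq C\rho\}$. We have $\Div(r^{-a}\nabla r)\geq r^{-a-1}/8$. Integrating the divergence of $|\psi|\,\eta(x/(2\rho))(1-\eta)\,r^{-a}\nabla r$, we obtain
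\[
\int_{\Omega_{4\rho}\setminus\Omega_1}|\psi|r^{-a-1}\leq C\int_{\Sigma_{2\rho}\setminus\Sigma_2}|\psi|r^{-a}+C\int_{\Omega_{2\rho}\setminus\Omega_2}|\nabla\psi|r^{-a}+C\int_{\Omega_1\setminus\Omega_2}|\psi|.
\]
Now $|\psi|\leq|\cB|+C$ on $\Sigma$ and $|\nabla\psi|\leq|\cT|+C$. By \eqref{eq:growth} and \eqref{eq:psiu}, the right side is at most $C(1+\rho^{-a/2}\cF^{1/2})$. Since $a>n-2$,
\[
\Big|\int_\Omega\langle\psi,\cD\psi_0\rangle\Big|\leq C\rho^a+C\rho^{a/2}\cF^{1/2}=o(\mu+\cF).
\]

Next, $T(Ng)=T(\pi)$ where $\pi=Ng-\frac12\mathcal L_{\tilde X}g$. This tensor vanishes on $\{r\leq4\rho\}$ and satisfies $|\nabla^j\pi|\leq C\varphi r^{-j}$ for $j\leq2$. By Lemma \ref{lem:harmonic} and \eqref{eq:errors}, $\pi/\mu\to G\bar g$ in $C^2_{loc}(\R^n\setminus\{0\})$, where $G=-r^{2-n}/(n-2)$. On $\{r\geq2\}$, the spinor $\psi_0$ is harmonic and $R=0$, so
\[
DR(\pi)=-(n-1)\Delta N=-2(n-1)|\nabla\psi_0|^2=O(\mu^2r^{2-2n}).
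\]
By Lemmas \ref{lem:quadratic} and \ref{lem:bubbles}, $S(\eta\pi)=o(\mu)$. Thus \eqref{eq:ST} gives
\[
\mu^{-1}T(\eta\pi)\to-(n-1)\int_{\R^n}u_\infty\bar\Delta(\eta G).
\]
By \eqref{eq:growth}, the set $\{r\leq s\}$ contributes at most $C\mu s^{3/4}$ to $T(\pi)$. Lemma \ref{lem:bubbles} and \eqref{eq:measure} therefore give
\[
\mu^{-1}T((1-\eta)\pi)\to-(n-1)\int_{\R^n}(1-\eta)G\,d(\bar\Delta u_\infty).
\]
Since $u_\infty$ is Lipschitz and $\bar\Delta G=\omega\delta_0$, the two limits add up to $-(n-1)\omega u_\infty(0)$. The assertion follows from \eqref{eq:F}.
\end{proof}

Positivity of the mass gives a lower bound for $\cF$. Let $\phi=\psi-\gamma(\tilde X)\psi_0$. On $\{r\leq4\rho\}$, we have $\phi=\psi$ and $\nabla\phi=\cT$. Elsewhere, $R=0$ and $\nabla\phi=\cT+O(\varphi)$. Note that $\int_{\{\rho\leq r\leq1\}}\varphi^2=o(\mu)$. Suppose that $\{r\leq\tau\}\subset\Omega$, where $\tau=\tau_k\leq1$ and $\tau/\rho\to\infty$, and let $\xi$ be the mean of $\phi$ over $\{\tau/2\leq r\leq\tau\}$. Since $\cF=O(\mu)$, the rescaled form of Lemma \ref{lem:witten} gives
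\begin{equation}\label{eq:lower}
\cF\geq\Big(\frac{n-1}2\,\omega-o(1)\Big)\mu\,|\xi|^2-o(\mu).
\end{equation}

\begin{lemma}\label{lem:origin}
The origin lies in $U$.
\end{lemma}

\begin{proof}
Suppose that $u_\infty(0)=0$, so that $\cF=o(\mu)$. Then $\min_\Sigma r\to0$. Indeed, otherwise $\Omega$ would contain a fixed set $\{r\leq\delta\}$ along a subsequence, and $\bar\Delta u_\infty=n$ near the origin would force $u_\infty(0)<0$. Define $t\to0$ by
\[
8t=\max\{8\rho,\min\nolimits_\Sigma r\},
\]
and let $A=\{2t<r<16t\}$. Being connected, $\Sigma$ meets $\{r=8t\}$. Moreover,
\begin{equation}\label{eq:small}
\cF=o(t^{n-2}),\qquad\int_{\Omega\cap A}|\nabla\psi|^2=o(t^{n-2}).
\end{equation}
Thus $\psi$ is almost parallel on $\Omega\cap A$. The main task is to show that it is not small there.

Let $\chi\in[0,1]$ be a smooth function of $|\psi|$ that equals $1$ where $|\psi|\leq1/2$ and $0$ where $|\psi|\geq3/4$. Let $\tilde\nu$ be the vector field $|\psi|^{-2}\sum_i\langle\gamma(e_i)\psi,\psi\rangle e_i$, multiplied by a smooth function of $|\psi|$ that equals $0$ where $|\psi|\leq1/4$ and $1$ where $|\psi|\geq1/2$. Then $|\tilde\nu|\leq C$ and $|\nabla\tilde\nu|+|\nabla\chi|\leq C|\nabla\psi|$. The boundary condition gives $\tilde\nu=\nu$ on $\Sigma\cap\{|\psi|\geq1/2\}$.

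We apply Lemma \ref{lem:monotonicity} with $\tau=t^{1/4}$. For the field $Y$ from that lemma,
\[
\int_\Sigma\langle\nabla^\Sigma\chi,Y\rangle=\int_\Sigma\nu_i(\tilde\nu_iY_j-\tilde\nu_jY_i)\nabla_j\chi=\int_\Omega\nabla_i(\tilde\nu_iY_j-\tilde\nu_jY_i)\,\nabla_j\chi.
\]
On $\Sigma_\tau$, we have $|\psi_0+\gamma(\nu)\psi_0|\to\sqrt2$, so $\chi\leq4|\cB|^2$ there. Using $|\nabla\psi|\leq|\cT|+C$ and $2a>n$, we obtain
\begin{align*}
\int_{\Sigma\cap A}\chi r^{-a}&\leq C\tau^{-a}\cF+C\int_{\Omega_t\setminus\Omega_{2\tau}}\big(|\nabla\psi|^2r^{1-a}+|\nabla\psi|r^{-a}\big)\\
&\leq C\big(t^{1-a}\cF+t^{n/2-a}\cF^{1/2}+\tau^{5/4}\big)=o(t^{1/4}).
\end{align*}
In other words,
\begin{equation}\label{eq:thin}
\int_{\Sigma\cap A}\chi=o(t^{n-1}).
\end{equation}
Let $h$ be a cut-off function supported in $A$ with $|\nabla h|\leq C/t$. Integrating $\Div(h(1-\chi)\tilde\nu)$ and using \eqref{eq:small} and \eqref{eq:thin}, we get
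\[
\int_\Sigma h=\int_\Omega(1-\chi)\langle\nabla h,\tilde\nu\rangle+o(t^{n-1}).
\]
Together with \eqref{eq:density}, this shows that, for some $c_0>0$,
\begin{equation}\label{eq:thick}
\area(\Sigma\cap\{5t\leq r\leq11t\})\leq Ct^{n-1},\qquad\int_{\Omega\cap\{6t\leq r\leq10t\}}(1-\chi)\geq c_0t^n.
\end{equation}
By \eqref{eq:small} and \eqref{eq:thin}, the function $\chi1_\Omega$ has total variation $o(t^{n-1})$ in $A$. After rescaling by $t$, a subsequence converges in $L^1$ to a constant, which is less than $1$ by \eqref{eq:thick}. Hence
\begin{equation}\label{eq:nonzero}
|\psi|>1/2\quad\text{on $\Omega\cap A$ outside a set of volume $o(t^n)$.}
\end{equation}

Suppose that $t/\rho\to\infty$ along a subsequence. Then $\{r\leq8t\}\subset\Omega$. By \eqref{eq:small}, \eqref{eq:nonzero}, and the Poincar\'e inequality, the mean of $\phi=\psi+O(t)$ over $\{4t\leq r\leq8t\}$ has norm at least $1/2-o(1)$. Now \eqref{eq:lower} contradicts $\cF=o(\mu)$.

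Thus $t/\rho$ is bounded. By \eqref{eq:density} and the area bound in \eqref{eq:thick}, the points of $\{6t\leq r\leq10t\}$ within distance $\delta t$ of $\Sigma$ have volume at most $C\delta t^n$. By the second bound in \eqref{eq:thick}, $\Omega\cap A$ contains a ball of radius $\delta t$ for some fixed $\delta>0$. We return to the original scale. Along a subsequence, we find a fixed ball in $\{r\geq r_*\}\subset M$ on which $\nabla\psi\to0$ in $L^2$, while $\|\psi\|_{L^2}$ is bounded below by \eqref{eq:nonzero}. A subsequence of $\psi/\|\psi\|_{L^2}$ converges to a non-zero parallel spinor. Hence the ball is Ricci-flat, contrary to \eqref{eq:ricci}.
\end{proof}

\begin{lemma}\label{lem:centered}
The ball $B(0,1)$ is a component of $U$, and $\{r\leq3/4\}\subset\Omega$ for large $k$.
\end{lemma}

\begin{proof}
Let $B(c,1)$ be the component of $U$ that contains the origin, and fix $0<\tau<1-|c|$. For large $k$, the sphere $\{r=\tau\}$ lies in the interior of $\Omega$. Since $\Sigma$ is connected and has points near $\partial B(c,1)$, it follows that $\{r\leq\tau\}\subset\Omega$. By \eqref{eq:psiu}, $\phi\to\xi_0-\gamma(c)\xi_0$ in $L^2$ on $\{\tau/2\leq r\leq\tau\}$. This limit has squared norm $1+|c|^2$, whereas $2|u_\infty(0)|=1-|c|^2$. Comparing \eqref{eq:lower} with Lemma \ref{lem:F}, we obtain $1+|c|^2\leq1-|c|^2$. Thus $c=0$.
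\end{proof}

It remains to exclude further balls. This requires the much finer estimate $\cE_{1/4}=o(\mu^2)$, for which we need a better choice of $u$ near the origin.

\begin{lemma}\label{lem:single}
We have $U=B(0,1)$.
\end{lemma}

\begin{proof}
Let $u_0=(r^2-1)/2$ and
\[
u_*=f\int_1^r\Big(1+\frac{2(n-1)}{n-2}\,\mu t^{2-n}\Big)t\,dt.
\]
In $C^3_{loc}(\R^n\setminus\{0\})$, we have $u_*=u_0+O(\mu)$ and
\[
W_*:=x^i\partial_i-f\nabla u_*+u_*\nabla f=x^i\partial_i-f^2\nabla(u_*/f)=o(\mu).
\]
Identity \eqref{eq:W} holds for any function in place of $u$. With \eqref{eq:errors}, it shows that
\begin{equation}\label{eq:model}
\nabla^2u_*-g-u_*\Ric=o(\mu),\qquad\Delta u_*=n+o(\mu)\qquad\text{in }C^1_{loc}(\R^n\setminus\{0\}).
\end{equation}

Fix $s\in(0,1/16)$, to be chosen below. By Lemma \ref{lem:centered}, $\Sigma$ bounds a region $\tilde\Omega\subset\R^n$ that contains $B(0,3/4)$. On this region, let
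\[
\tilde g=\bar g+\eta(4x/s)(g-\bar g),\qquad\tilde u_*=u_0+\eta(4x/s)(u_*-u_0).
\]
We redefine $u$ as the solution of
\[
\Delta_{\tilde g}u=n+(1-\eta(2x/s))(\Delta_{\tilde g}\tilde u_*-n)\quad\text{in }\tilde\Omega,\qquad u=0\quad\text{on }\Sigma.
\]
The right side is $n+O(\mu)$ and equals $n$ on $\Omega_s$. Thus $(\Omega,u)$ is again $(o(1),s)$-admissible, and $\cI_{2s}=O(\mu^2)$ by \eqref{eq:growth}. By Lemmas \ref{lem:gradient} and \ref{lem:bubbles}, every limit of $u$ has Laplacian $n$ in $U$ and vanishes on $\partial U$. Hence we still have $u\to u_\infty$ on $U$.

Let $v=u-\tilde u_*$. By \eqref{eq:model}, $\Delta_{\tilde g}v=o(\mu)$ in $C^1(B(0,3/4))$. Thus $v\to0$ in $C^{2,\alpha}(B(0,1/2))$. Since $\tilde g=\bar g+O(\mu)$, it follows that $\bar\Delta v=o(\mu)$ in $C^{0,\alpha}(B(0,1/2))$. On this ball, $v$ therefore differs from a Euclidean harmonic function by $o(\mu)$ in $C^2$. Moreover, \eqref{eq:model} gives $E=\partial^2v+o(\mu)$ on $\{1/4\leq r\leq1/2\}$. The mean value property and the maximum principle yield
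\[
\sup_{B(0,1/4)}|\partial^2v|\leq C\cE_{1/4}^{1/2}+o(\mu),
\]
where $C$ is independent of $s$.

We now take $b=\partial v(0)=o(1)$ in the definition of $X$, increasing $\eps=o(1)$ so that $|b|\leq\eps s$. On $A_s$,
\[
|W|=|W_*+b-f\nabla v+v\nabla f|=|b-\partial v|+o(\mu)\leq Cs\,\cE_{1/4}^{1/2}+o(\mu).
\]
Since $\Sigma\cap A_s=\emptyset$, Proposition \ref{prop:energy} gives $\cE_{1/4}\leq Cs^n\cE_{1/4}+o(\mu^2)$. Choosing $s$ small, we conclude that $\cE_{1/4}=o(\mu^2)$.

If $B(c,1)$ were another component of $U$, Lemma \ref{lem:curl} with $M_k=1$ would show that $x-c$ is radial on an open set. This forces $c=0$, a contradiction.
\end{proof}

Since $\Sigma$ is connected, Lemmas \ref{lem:bubbles} and \ref{lem:single} show that all of $\Sigma$ converges to the centered unit sphere, in Hausdorff distance and with multiplicity one. By Allard's theorem \cite[Theorem 24.2]{Simon} and Schauder estimates, it converges as a graph in $C^2$. This proves Theorem \ref{thm:centering}.

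\appendix

\section{The canonical foliation after Eichmair--Koerber}\label{app:foliation}

We use the following existence and local uniqueness result.

\begin{theorem}[{\cite[Section 2]{EK}}]\label{thm:foliation}
Let $(M,g)$ be as in Theorem \ref{thm:main}. The complement of a compact set is foliated by stable CMC spheres. There are $\delta>0$ and $\lambda_0>1$ such that a CMC hypersurface $\Sigma$ is a leaf whenever, for some $\lambda>\lambda_0$, $\lambda^{-1}\Sigma$ is a graph of $C^2$-norm less than $\delta$ over the centered unit sphere.
\end{theorem}

The uniqueness statement appears in \cite{EK} in the following form. By Lyapunov--Schmidt reduction, a CMC graph of this kind belongs to a family $\Sigma_{\xi,\lambda}$ parametrized by center and volume, and $\xi$ is a critical point of the area on this family. For large $\lambda$, there is exactly one critical point with $|\xi|<1/2$, and it defines the leaf. The hypotheses there are $C^3$-decay of $g-\bar g$ at a rate greater than $(n-2)/2$, integrable $R=o(r^{-n})$, and $m\neq0$. They hold in our setting. Only the end of $M$ enters the construction.

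\section{An area growth estimate for CMC hypersurfaces}

We use the normalization of Section \ref{sec:torsion} and assume that \eqref{eq:A1} holds on $\{r\geq t\}$ with $\eps=\eps_0$. The monotonicity formula \cite[\S17]{Simon} gives
\begin{equation}\label{eq:density}
\area(\Sigma\cap B(x,\delta))\geq\delta^{n-1}/C\qquad\text{for }x\in\Sigma_{2t}\text{ and }\delta\leq\ell(x)/4.
\end{equation}
We also need a weighted variant of that formula. Recall that $a=n-5/4$.

\begin{lemma}\label{lem:monotonicity}
There is $\tau_0=\tau_0(n)\in(0,1/4)$ with the following property. For $2t\leq\tau\leq\tau_0$, there is a vector field $Y$ supported in $\{t\leq r\leq2\tau\}$ with $|Y|+r|\nabla Y|\leq Cr^{1-a}$ such that, for every smooth $\chi\geq0$,
\[
\int_{\Sigma\cap\{2t\leq r\leq\tau\}}\chi r^{-a}\leq C\tau^{-a}\int_{\Sigma\cap\{\tau\leq r\leq2\tau\}}\chi+C\Big|\int_\Sigma\langle\nabla^\Sigma\chi,Y\rangle\Big|.
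\]
\end{lemma}

\begin{proof}
Let $Y=\eta(x/t)(1-\eta(x/\tau))\,r^{1-a}\nabla r$. We have $\nabla^2(r^2/2)=g+O(\eps_0)$, and $\eta$ is non-decreasing. On $\{r\leq\tau\}$, it follows that
\[
\Div_\Sigma Y-H\langle Y,\nu\rangle\geq(n-1-a-C\eps_0-C\tau_0)\,\eta(x/t)\,r^{-a}\geq\tfrac18\eta(x/t)\,r^{-a}.
\]
Now apply the first variation formula to $\chi Y$.
\end{proof}

\section{Some facts about spinors}\label{app:spinors}

Let $(M,g)$ be as in Theorem \ref{thm:main}\,(b). We work on the sum of two copies of the spinor bundle, with the real inner product and with $\gamma(v)(\alpha_1,\alpha_2)=(iv\cdot\alpha_2,iv\cdot\alpha_1)$. Then $\gamma(v)$ is symmetric and $\gamma(v)^2=|v|^2$. If $\xi$ lies in the first summand, then $\langle\gamma(v)\xi,\xi\rangle=0$. Let $\cD=\sum_i\gamma(e_i)\nabla_{e_i}$. On a smooth compact region $\Omega$,
\begin{equation}\label{eq:green}
\int_\Omega\big(\langle\cD\psi,\phi\rangle+\langle\psi,\cD\phi\rangle\big)=\int_{\partial\Omega}\langle\gamma(\nu)\psi,\phi\rangle.
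\end{equation}
The two conditions $\gamma(\nu)\psi=\pm\psi$ are sums of MIT bag boundary conditions. They are elliptic and adjoint to each other; see \cite{HMR}. Under either of them, the Lichnerowicz formula reads
\begin{equation}\label{eq:lichnerowicz}
\int_\Omega|\cD\psi|^2=\int_\Omega\Big(|\nabla\psi|^2+\frac R4|\psi|^2\Big)+\frac12\int_{\partial\Omega}H|\psi|^2.
\end{equation}
In Section \ref{sec:centering}, $\Omega$ is connected, $H>0$ on $\Sigma$, and $H=0$ on $\partial\Omega\setminus\Sigma$. Both problems then have trivial kernel, so they are uniquely solvable, with smooth solutions for smooth data.

We trivialize the bundle over the end by orthonormalizing the coordinate frame, and we fix a constant unit spinor $\xi_0$ in the first summand. The next two lemmas are stated in the original scale.

\begin{lemma}\label{lem:harmonic}
There is a smooth section $\psi_0$ of the first summand that vanishes on $\{r\leq4r_*\}$, such that $\cD\psi_0$ has compact support and
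\[
\psi_0=\Big(1-\frac{n-1}{2(n-2)}\,mr^{2-n}\Big)\xi_0+o_2(r^{2-n}).
\]
\end{lemma}

\begin{proof}
Let $D$ be the Dirac operator on the first summand, and let $\psi_*$ be the explicit term above. By conformal covariance and \eqref{eq:decay}, $D\psi_*=o_2(r^{1-n})$. The fundamental solution of the Euclidean Dirac operator is homogeneous of degree $1-n$. Since $1<n-1<n$, convolution with it maps the weighted $C^{1,\alpha}$-space of sections of order $o(r^{1-n})$ boundedly to the weighted $C^{2,\alpha}$-space of sections of order $o(r^{2-n})$. The difference of the two Dirac operators, multiplied by $\eta(x/L)$, has small norm between these spaces if $L$ is large. A Neumann series gives $\psi_1=o_2(r^{2-n})$ with $D\psi_1=-D\psi_*$ near infinity. We obtain $\psi_0$ by cutting off $\psi_*+\psi_1$.
\end{proof}

\begin{lemma}\label{lem:witten}
Let $t_k\to\infty$, and let $\phi_k$ be sections over $\{r\leq t_k\}$ with $\gamma(\nu)\phi_k=\phi_k$ on $\partial M$. Let $\xi_k$ be the mean of $\phi_k$ over $\{t_k/2\leq r\leq t_k\}$. Then
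\[
\int_{\{r\leq t_k\}}\Big(|\nabla\phi_k|^2+\frac R4|\phi_k|^2\Big)\geq\Big(\frac{n-1}2\,\omega\,m-o(1)\Big)|\xi_k|^2.
\]
\end{lemma}

\begin{proof}
We may assume that $|\xi_k|=1$, that $\xi_k\to\xi$, and that the left side is bounded. Hardy's inequality and the Poincar\'e inequality on the outer annulus give
\[
\int_{\{L\leq r\leq t_k\}}r^{-2}|\phi_k-\xi_k|^2\leq C(n)\int_{\{L\leq r\leq t_k\}}|\partial\phi_k|^2.
\]
Since $|\partial\phi_k|\leq C|\nabla\phi_k|+Cr^{1-n}|\phi_k|$, both sides are bounded if $L$ is fixed and large. A subsequence converges weakly in $H^1_{loc}(M)$ to a section $\phi$. It satisfies the boundary condition, and $\nabla\phi$ and $(\phi-\xi)/r$ are square integrable on the end. For such sections, Witten's formula \cite{Witten}, \cite[Section 6]{Bartnik} states that
\[
\int_M\Big(|\nabla\phi|^2+\frac R4|\phi|^2-|\cD\phi|^2\Big)=\frac{n-1}2\,\omega\,m\,|\xi|^2.
\]
As in \eqref{eq:lichnerowicz}, the minimal boundary does not contribute. The assertion follows by lower semicontinuity.
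\end{proof}

\section{A remark on filling in an end}

\begin{lemma}\label{lem:fill}
Let $(M,g)$ be as in Theorem \ref{thm:main}. There is a complete metric of non-negative scalar curvature on $\R^n$ that agrees with $g$ near infinity.
\end{lemma}

\begin{proof}
We rescale as in Section \ref{sec:torsion} with $\lambda\to\infty$. Let $g'$ be obtained from $g$ by cutting off $\sigma$, so that $g'=(1+2\varphi/(n-2))\bar g$ on $\{1\leq r\leq2\}$ and $g'=g$ on $\{r\geq3\}$. Its scalar curvature is $o(\mu)$ on $\{1\leq r\leq3\}$ and zero on $\{r\geq3\}$. Let $h=\exp(-\Lambda/(4-r))$ for $r<4$ and $h=0$ otherwise. For fixed large $\Lambda$, we have $\Delta_{g'}h\geq h$ on $\{r\geq1\}$. For fixed $\delta>0$ and large $\lambda$, the metric $(1-\delta\mu h)^{4/(n-2)}g'$ therefore has non-negative scalar curvature on $\{r\geq1\}$.

On $\{1\leq r\leq2\}$, this metric has the form $w(r)^{4/(n-2)}\bar g$. The function $r^{n-1}w'$ is non-increasing, and it is negative if $\delta$ is small. We extend it from $[3/2,2]$ to a smooth non-increasing function on $[0,2]$ that vanishes near $0$. This extends $w$ to a positive superharmonic function on the ball and gives the required metric.
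\end{proof}

\end{document}
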